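\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\PSL{\mathrm{PSL}}
\def\PSU{\mathrm{PSU}}
\def\Sz{\mathrm{Sz}}
\def\bA{\mathbf{A}}
\def\bG{\mathbf{G}}

\title{Finite generalised octagons with a point-transitive\\ collineation group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all but finitely many finite thick generalised octagons with a point-transitive collineation group are Ree--Tits octagons or their duals. No primitivity or flag-transitivity is assumed, and the parameters are arbitrary. Furthermore we show, with no exceptions, that a point-transitive collineation group of a finite thick generalised octagon is almost simple. In particular, no such octagon admits a collineation group acting sharply transitively on its points.
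\end{abstract}

\section{Introduction}

Up to duality, the only finite thick generalised octagons that have been found are the Ree--Tits octagons, the buildings of the groups ${}^2F_4(q)$. It is conjectured that there are no others, but a proof is far out of reach. A more approachable question is how much symmetry forces an octagon to be a Ree--Tits octagon. Parkinson, Temmermans and Van Maldeghem \cite{PTV} single out two problems of this kind as motivation for their study of automorphisms: to classify the finite polygons with a flag-transitive group (see also \cite[Appendix~E, Problem~7]{mal}), and to classify those with a group acting sharply transitively on points. Both are special cases of the problem of classifying the polygons with a point-transitive group. In this paper we study that problem for octagons.

Previous results assume either a particular group or a much stronger kind of transitivity. Buekenhout and Van Maldeghem dealt with point-transitive actions of the groups displayed in the $\mathbb{ATLAS}$ \cite{BM93}, and classified the distance-transitive polygons \cite{BM94}. Schneider and Van Maldeghem \cite{SM} showed that a flag-transitive, point-primitive and line-primitive group of a hexagon or octagon is almost simple of Lie type. Bamberg, Glasby, Popiel, Praeger and Schneider \cite{BGPPS} reached the same conclusion from point-primitivity alone. Point-primitive actions of Suzuki and Ree groups are treated in \cite{MP}, and a large class of point-primitive actions of linear groups in \cite{GPP}. For quadrangles, Burness, Feng and Lu \cite{BFL} have recently settled the case of flag-transitive groups that are primitive on points and on lines. In the primitive setting one has the O'Nan--Scott Theorem and the lists of maximal subgroups. For a group that is merely transitive, neither is available.

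We show that transitivity on points is nevertheless enough: apart from at most finitely many exceptions, a finite thick point-transitive octagon is a Ree--Tits octagon or the dual of one. Most steps of the proof hold with no exceptions at all. The group is always almost simple, and if its socle is of Lie type in characteristic~$2$ then the octagon is a known one. It follows that no octagon admits a sharply point-transitive group, which solves the second problem above for octagons. This contrasts with projective planes and quadrangles, where such groups are plentiful.

We expect that there are no exceptions, but we do not prove this, and we do not compute a bound on their size. Nor do our arguments cover hexagons.

The proof rests on two facts. The first is that every $2$-group of collineations fixes either a tree or a thick suboctagon, and always fixes a chamber. The second is that every orbit of a point-transitive group, on points or on lines, has a length that is a small multiple of $(1+st)(1+s^2t^2)$. By the first fact, in a group of Lie type in odd characteristic~$p$ the normaliser of a suitable maximal torus fixes a point or a line. The length of the resulting orbit then has too large a $p$-part to be compatible with the second fact.

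We use the eigenvalue techniques of \cite{PTV}, sharpened by reduction modulo a prime. This reduction is an instance of the Brauer construction \cite{bro}. The use of the character of an involution goes back to G.~Higman's work on Moore graphs (see \cite[Chapter~3]{cam}). Lemma~\ref{lem:sub} is an inequality of the kind proved by Thas \cite{thas}, and Lemma~\ref{lem:abelian} begins with an observation from \cite{SM}. Fixed subgeometries of involutions also drive Gill's work \cite{gill} on transitive projective planes. The classification of finite simple groups is needed only for Theorem~\ref{thm:main}.

Section~\ref{sect:2} contains the definitions and the precise statements. In Section~\ref{sect:3} we study $2$-groups of collineations of an arbitrary finite octagon. In Section~\ref{sect:4} we exclude abelian normal subgroups, and in Section~\ref{sect:5} we complete the reduction to almost simple groups. Groups of Lie type in characteristic~$2$ are treated in Section~\ref{sect:6}, and the remaining groups in Section~\ref{sect:7}. The eigenvalue techniques are collected in Appendix~\ref{app:A}.

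\section{Definitions and statement of results}\label{sect:2}

\subsection{Definitions}

A \textit{generalised octagon} is a point-line geometry whose incidence graph has diameter~$8$ and girth~$16$. The points and lines are its \textit{elements}, and distances are measured in the incidence graph. Elements at distance $8$ are \textit{opposite}. A \textit{chamber} (or flag) is an incident point-line pair. The octagon is \textit{thick} if every element is incident with at least three others.

Throughout, $\Gamma$ is a finite thick generalised octagon with parameters $(s,t)$. Thus each line has $s+1$ points and each point is on $t+1$ lines. We put
$$
w=st,\qquad r=\sqrt{2w},\qquad \Lambda=(s+1)(t+1),\qquad \Phi=(1+w)(1+w^2).
$$
By \cite{FH,hig}, $r$ is an integer, $s\le t^2$ and $t\le s^2$. Hence $w$ is even, $w\ge 8$, and $w^{1/3}\le s,t\le w^{2/3}$. There are $v=(s+1)\Phi$ points, $(t+1)\Phi$ lines and $\Lambda\Phi$ chambers. We have
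$$
w^3<v\le w^4,
$$
and likewise for the number of lines. A set of mutually opposite points, or of mutually opposite lines, has at most $1+w^2$ members. For $\eta\in\{-1,0,1\}$ let
$$
\lambda_\eta=s+t+\eta r,\qquad \Phi_\eta=\Lambda-\lambda_\eta=w+1-\eta r .
$$
The three numbers $\Phi_\eta$ are odd and pairwise coprime, and their product is~$\Phi$.

If $X$ is a collineation or a group of collineations, then $\Gamma_X$ denotes its \textit{fixed element structure}. We use the following standard facts.
\begin{enumerate}
\item[(F1)] $\Gamma_X$ is empty, or a set of mutually opposite elements, or a tree of diameter at most~$8$, or a (possibly non-thick) suboctagon \cite[\S4.4]{mal}.
\item[(F2)] A non-thick octagon in which every point is on at least three lines is the \textit{double} of a thick generalised quadrangle. That is, its points are the elements of the quadrangle and its lines are the chambers \cite[Theorem~1.6.2]{mal}.
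\item[(F3)] A proper thick suboctagon has parameters $s'<s$ and $t'<t$ \cite[Theorem~1.8.8]{mal}.
\end{enumerate}
A tree may consist of a single element. If the midpoint of a tree is an edge, then by its \textit{centre} we mean the point on that edge. Thus if $\Gamma_X$ is a tree then every collineation normalising $X$ fixes its centre.

We write $n_p$ for the $p$-part of an integer $n$. A finite group is \textit{almost simple} if its socle is a nonabelian simple group. We do not count $A_6$, $\PSU_3(3)$ and ${}^2F_4(2)'$ among the simple groups of Lie type in characteristic~$2$.

\subsection{Statement of results}

Our main result is the following.

\begin{thm}\label{thm:main}
Up to isomorphism, all but finitely many finite thick generalised octagons admitting a point-transitive collineation group are Ree--Tits octagons or duals of Ree--Tits octagons.
\end{thm}

By duality the same is true for line-transitive groups. The first step of the proof (Section~\ref{sect:3}) involves no transitivity.

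\begin{thm}\label{thm:two}
Let $D$ be a $2$-group of collineations of a finite thick generalised octagon~$\Gamma$. Then $D$ fixes a chamber, and $\Gamma_D$ is a tree or a thick suboctagon.
\end{thm}

In Sections~\ref{sect:4} and~\ref{sect:5} we prove:

\begin{thm}\label{thm:simple}
If $G$ is a point-transitive collineation group of a finite thick generalised octagon with parameters $(s,t)$, then $s$ is even and $G$ is almost simple.
\end{thm}

An almost simple group has even order by the Feit--Thompson Theorem, while $v$ is odd when $s$ is even. Hence:

\begin{cor}
No finite thick generalised octagon admits a soluble point-transitive collineation group, or a collineation group acting sharply transitively on its points.
\end{cor}

The last two theorems are proved in Sections~\ref{sect:6} and~\ref{sect:7}. In both of them, $G$ is a point-transitive collineation group of~$\Gamma$ with socle~$T$.

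\begin{thm}\label{thm:even}
If $T$ is of Lie type in characteristic~$2$, then $T\cong{}^2F_4(q)$ and $\Gamma$ is the Ree--Tits octagon of $T$ or its dual.
\end{thm}

\begin{thm}\label{thm:odd}
If $T$ is an alternating group or a group of Lie type in odd characteristic, then $|T|$ is bounded by an absolute constant.
\end{thm}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:simple}, \ref{thm:even} and~\ref{thm:odd}. Indeed, by the classification of finite simple groups these leave only finitely many possible socles for an exception, and $v\le|G|\le|\mathrm{Aut}(T)|$.

\section{Two-groups of collineations}\label{sect:3}

In this section we prove Theorem~\ref{thm:two}. Let $\theta$ be an involutory collineation of $\Gamma$.

\begin{lemma}\label{lem:cover}
Let $x$ be a point. If $x$ is not opposite $x^\theta$, then $x$ is at distance at most $3$ from a fixed element. If $x$ is opposite $x^\theta$, then the number of fixed points at distance $4$ from $x$ is congruent to $t+1$ modulo~$2$. The dual statements also hold.
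\end{lemma}

\begin{proof}
The involution permutes the geodesics joining $x$ and $x^\theta$, and it preserves such a geodesic if and only if it fixes its midpoint. In the first case there is one geodesic. In the second case there are $t+1$, and every fixed point at distance $4$ from $x$ is the midpoint of exactly one of them.
\end{proof}

Suppose that $\theta$ fixes $f$ points, $l$ lines and $e$ chambers, and put $\beta=1-f-l+e$. Let $d_k$ be the number of points $x$ with $d(x,x^\theta)=2k$. Counting these points from the midpoints of their geodesics gives
$$
d_0=f,\qquad d_1=(s+1)l-e,\qquad d_2=s\big((t+1)f-e\big),\qquad d_3=wd_1 .
$$
Substituting in (\ref{eq:chi}), we find that the character value $\chi(\theta)$ defined there satisfies
\begin{equation}\label{eq:inv}
(s+t)(s^2+t^2)\,\chi(\theta)=s^2(s+t)(f-l)+(1+w)(w^2+\beta).
\end{equation}

\begin{prop}\label{prop:mixed}
If $s$ is odd, then $\Gamma_\theta$ is a thick suboctagon or a tree whose centre is a point.
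\end{prop}

\begin{proof}
Here $t$ is even. Thus $\Lambda$ is even and each $\lambda_\eta$ is odd. Let $C$ be the incidence matrix of $\Gamma_\theta$, with rows indexed by points. Modulo $2$, the matrix $CC^\top$ equals the matrix $M_\theta$ of Lemma~\ref{lem:brauer}. So by that lemma,
\begin{equation}\label{eq:nil}
1+\chi(\theta)=\text{the multiplicity of $0$ as a root of }\det(XI-CC^\top)\bmod 2 .
\end{equation}
The number of lines is odd, so $l\ge1$.

Suppose that $f=0$. By Lemma~\ref{lem:cover} no point is opposite its image. Therefore $v=d_1+d_3$, which gives $l=1+w^2$ and $\beta=-w^2$. Now (\ref{eq:inv}) gives $\chi(\theta)=-s^2(1+w^2)/(s^2+t^2)<-1$, contradicting (\ref{eq:nil}).

So by (F1), $\Gamma_\theta$ is a tree or a suboctagon. In $\Gamma_\theta$ each point has odd valency and each line has even valency.

Suppose that $\Gamma_\theta$ is a non-thick suboctagon. By (F2) it is the double of a quadrangle with parameters $(a,b)$, where $a$ and $b$ are even. Then $\beta=a^2b^2$ and $f-l=1-\beta$. The eigenvalues of $CC^\top$ are as follows: $0$ and $a+b+2$, each simple; the odd numbers $a+1$ and $b+1$; and the roots of $(X-a-1)(X-b-1)=a+b$, whose product $ab+1$ is odd. Hence $\chi(\theta)=1$. After division by $s-1$, equation (\ref{eq:inv}) becomes
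\begin{equation}\label{eq:thin}
\beta\,(s^2+s+1+st)=t^2\big(s+t(s^2+s+1)\big).
\end{equation}
For each line $L$ opposite $L^\theta$, let $n(L)$ be the number of fixed lines at distance $4$ from~$L$. Each fixed line has $s-1$ points that are not fixed, so $\sum n(L)=l(s-1)st^2$. Each fixed line is opposite $\beta$ fixed lines, and two opposite fixed lines are joined by $s-1$ geodesics outside $\Gamma_\theta$. So $\sum n(L)(n(L)-1)=l\beta(s-1)$. By Lemma~\ref{lem:cover} each $n(L)$ is even, whence $n(L)(n(L)-1)\ge n(L)$ and $\beta\ge st^2$. With (\ref{eq:thin}) this gives $t\ge s^2$. Thus $t=s^2$, which is impossible because $s$ is odd and $t$ is even.

Finally, suppose that $\Gamma_\theta$ is a tree whose centre is a line $L$. The leaves of the tree are points, so all of its elements are at distance at most $3$ from $L$. Let $y$ be any point at distance $3$ from $L$, and extend the geodesic from $L$ to $y$ to a point $x$ at distance $7$ from $L$. The only element at distance at most $3$ from $L$ and at most $4$ from $x$ is $y$. So $y$ is fixed, by Lemma~\ref{lem:cover}. Hence $\Gamma_\theta$ is the ball of radius $3$ centred at $L$, and so $\beta=0$ and $f-l=s+(s^2-1)t$.

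The eigenvalues of $C^\top C$ are the odd numbers $s$ and $s+t$, together with the two roots of $X^2-(2s+t+1)X+s(s+1)$. So $0$ is a simple root of its characteristic polynomial modulo~$2$. The matrix $CC^\top$ has $f-l$ further zero eigenvalues, and therefore $\chi(\theta)=f-l$. Equation (\ref{eq:inv}) now reads
$$
(s+t)\big(s+(s^2-1)t\big)=s^2(1+st).
$$
This simplifies to $t^2(s^2-1)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $s$ and $t$ are both even, then the number of chambers is odd, so $D$ fixes a chamber. Every element of $\Gamma_D$ has odd valency in $\Gamma_D$, and the result follows from (F1).

Otherwise we may assume, up to duality, that $s$ is odd and $t$ is even. We use induction on $|D|$. Let $\theta$ be a central involution of $D$. If $\Gamma_\theta$ is a thick suboctagon, we apply the induction hypothesis to the group induced on it by $D$. If not, then by Proposition~\ref{prop:mixed} it is a tree whose centre is a point. Then $D$ fixes this point and one of the $t+1$ lines through it, and $\Gamma_D$ is a subtree of $\Gamma_\theta$.
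\end{proof}

\begin{cor}\label{cor:count}
An involution $\theta$ fixes fewer than $\Phi$ points, and $O(w^2)$ elements in all. If $\Gamma_\theta$ is a thick suboctagon with parameters $(s',t')$, then $s't'\le w^{1/2}$. If moreover $s$ is even, then $s't'\ge cw^{1/4}$ for an absolute constant $c>0$.
\end{cor}

\begin{proof}
The upper bound on $s't'$ is Lemma~\ref{lem:sub}. So a fixed suboctagon has at most $w^2$ points and at most $w^2$ lines. A fixed tree lies in a ball of radius $4$, which has $O(w^2)$ elements and at most $1+s(t+1)(1+w)<\Phi$ points.

If $s$ is even and $\Gamma_\theta$ is thick, then by Lemma~\ref{lem:cover} every line is at distance at most $4$ from a fixed line. Hence $w^3=O(lw^2)$, and $l\le(s't')^4$.
\end{proof}

\section{Abelian normal subgroups}\label{sect:4}

From now on $G$ is a point-transitive collineation group of $\Gamma$. We begin with some facts that are used repeatedly.

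\begin{lemma}\label{lem:basic}\mbox{}
\begin{enumerate}
\item The parameter $s$ is even, and so $v$ is odd.
\item Every $G$-orbit of points or lines has length $\Phi\tau$ for an integer $\tau\le w^{2/3}+1$.
\item Let $S$ be a Sylow $2$-subgroup of a normal subgroup $N$ of $G$. Suppose that $D\le S$ is the only $G$-conjugate of $D$ contained in $S$. Then $N_G(D)$ is transitive on the points of $\Gamma_D$. If $\Gamma_D$ is a tree, then these points all lie on one line.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By Theorem~\ref{thm:two}, a Sylow $2$-subgroup of $G$ fixes a point.

2. For points, take $\tau=s+1$. For an orbit of lines, every point lies on the same number $\tau\le t+1$ of its lines, and so its length is $v\tau/(s+1)$.

3. Each point stabiliser $N_x$ contains a Sylow $2$-subgroup of $N$. If $D$ fixes $x$ and $x^g$, then $D$ and $gDg^{-1}$ both lie in $N_x$. They are conjugate in $N_x$, by Sylow's Theorem and the hypothesis on $D$. So some element of $N_G(D)$ maps $x$ to $x^g$. If $\Gamma_D$ is a tree, then all of its points are therefore at the same distance from its centre, and this distance is $0$ or~$1$.
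\end{proof}

\begin{prop}\label{prop:abelian}
The group $G$ has no nontrivial abelian normal subgroup.
\end{prop}

\begin{proof}
Suppose that $N\ne1$ is an elementary abelian normal $p$-subgroup. All $N$-orbits on points have the same length $n>1$, which divides $v$. In particular $p$ is odd.

If $N$ fixed a line then it would fix a whole $G$-orbit of lines. These lines are not mutually opposite, by Lemma~\ref{lem:basic}, and so $N$ would fix a point. Hence $p$ divides the number of lines as well as the number of points. Therefore $p\nmid st$, and the three numbers $\lambda_\eta$ are distinct modulo $p$.

Let $M$ be the matrix of Appendix~\ref{app:A}. For each eigenvalue $\lambda$ of $M$, let $m_\lambda$ be its multiplicity, let $\mu_\lambda$ be its multiplicity on the space of $N$-invariant vectors, and put $\delta_\lambda=n\mu_\lambda-m_\lambda$. Then $\delta_\Lambda=n-1$. By Lemma~\ref{lem:brauer}, the sum of the $\delta_\lambda$ over each residue class modulo $p$ is zero.

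Let $h$ be an integer polynomial, let $x$ be a point, and let $\kappa$ be the sum of the entries $h(M)_{xy}$ with $y\in x^N\setminus\{x\}$. This integer does not depend on $x$, because $G$ is transitive. Comparing the trace of $h(M)$ on the $N$-invariant vectors with its full trace gives
$$
v\kappa=\sum_\lambda h(\lambda)\delta_\lambda .
$$
In each of the following cases we choose $h$ so that the right hand side is $(n-1)K$ with $K>0$.
\begin{enumerate}
\item[(a)] No $\lambda_\eta$ is divisible by $p$. Take $h=X$. Either $p\nmid\Phi$, in which case $K=\Lambda$ and $n\mid s+1$; or $\Lambda\equiv\lambda_\eta$ for some $\eta$, in which case $K=\Phi_\eta$ and $n\mid\Phi_\eta$.
\item[(b)] $p\mid\lambda_a$ and $p\nmid\Lambda$. Take $h=X(X-\lambda_a)$. Here $\Lambda\equiv\lambda_b$ for some $b\ne a$. So $K=h(\Lambda)-h(\lambda_b)=\Phi_b(\Phi_a+\lambda_b)$ and $n\mid\Phi_b$.
\item[(c)] $p\mid\lambda_a$ and $p\mid\Lambda$. Take $h=X(X-\lambda_a)$. Then $K=\Lambda\Phi_a$ and $n\mid(s+1)\Phi_a$.
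\end{enumerate}
Since $v$ and $n$ are odd, $\kappa$ is even. Therefore
\begin{equation}\label{eq:2v}
(n-1)K\ge2v .
\end{equation}
This is plainly false in case (a).

Suppose that $w\ge50$. Then $s,t\ge4$, and it follows that $s+t\le w/3$ and $r\le w/5$. Consequently $\Phi_{-1}<\frac32\Phi_1$, $\Lambda<\frac43\Phi_0$ and $\lambda_b<\Phi_a$. In case (b) we get $(n-1)K<2\Phi_b^2\Phi_a<3\Phi\le v$. In case (c) we get $(n-1)K<(s+1)\Lambda\Phi_a^2<2v$. Both contradict (\ref{eq:2v}).

If $w<50$ then $(s,t)$ is one of $(2,4)$, $(4,2)$, $(6,3)$, $(4,8)$ and $(8,4)$. Cases (b) and (c) then arise only for $p=3$ and $p=5$, with the following values of $(v_p-1)K$.
$$
\begin{array}{|c||c|c|c|c|c|}
\hline
(s,t)&(2,4)&(4,2)&(6,3)&(4,8)&(8,4)\\
\hline\hline
v&1755&2925&43225&169125&304425\\
\hline
p=3&3510&1080&-&2970&38610\\
\hline
p=5&300&1800&9600&139500&27000\\
\hline
\end{array}
$$
So (\ref{eq:2v}) forces $(s,t)=(2,4)$, $n=27$ and $\kappa=2$. Off the diagonal we have $h(M)=A_2+5A_1$. Hence $x^N$ contains a point $x^g$ at distance $4$ from $x$, where $g\in N$ has order~$3$. The points $x$, $x^g$ and $x^{g^2}$ are mutually at distance $4$, and the girth is $16$. So the geodesics joining them have a unique common point, which is fixed by $g$.

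Thus $N$ is not semiregular on points, and so $N_x\ne1$. This group fixes $x^N$ pointwise, so it fixes a chamber. In its fixed element structure every line has $3$ points and every point is on $2$ or $5$ lines. By (F1), (F3) and the dual of (F2), this structure is a suboctagon with parameters $(2,1)$, and so it has $45$ points. But it is $N$-invariant, and $27\nmid45$.
\end{proof}

\section{Reduction to almost simple groups}\label{sect:5}

In this section we complete the proof of Theorem~\ref{thm:simple}. By Proposition~\ref{prop:abelian}, the socle of $G$ is a product $N=T_1\times\cdots\times T_k$ of nonabelian simple groups. Suppose for a contradiction that $k\ge2$.

Let $S=S_1\times\cdots\times S_k$ be a Sylow $2$-subgroup of $N$. Each $S_j$ is nontrivial, by the Feit--Thompson Theorem. Every $N$-orbit on points has odd length, and so it meets $\Gamma_S$. For $J\subseteq\{1,\ldots,k\}$, let $\Gamma(J)$ be the fixed element structure of $\prod_{j\in J}S_j$.

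\begin{lemma}\label{lem:tower}
If $i\notin J$, then $\Gamma(J)$ is a thick suboctagon, and $T_i$ acts faithfully on it.
\end{lemma}

\begin{proof}
The group $T_i$ preserves $\Gamma(J)$. If it acted trivially then it would fix a point in each $N$-orbit. Being normal in $N$, it would then fix all points. So the action is faithful.

Suppose that $\Gamma(J)$ is a tree. Then so is $\Gamma_S$, and by Lemma~\ref{lem:basic} it has at most $s+1$ points. Hence every $N$-orbit on points has length at least $\Phi$. By Corollary~\ref{cor:count}, $T_i$ therefore fixes no point. So the centre of $\Gamma(J)$, which is fixed by $T_i$, is a line $L$. All lines in $L^N$ are fixed by $T_i$, and so they are mutually opposite. Thus they cover at most $(s+1)(1+w^2)<\Phi$ points. But they cover an $N$-orbit of points, a contradiction. Now apply Theorem~\ref{thm:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
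Let $\Sigma_j=\Gamma(\{1,\ldots,k\}\setminus\{j\})$. Let $v_j$ be its number of points, and let $w_j$ be the product of its parameters. By Lemma~\ref{lem:tower}, $\Sigma_j$ is reached from $\Gamma$ by passing $k-1$ times to a proper thick suboctagon. So Lemma~\ref{lem:sub} gives
$$
v_j\le w_j^4\le w^{4/2^{k-1}} .
$$

Choose a point of $\Gamma_S$ in each $N$-orbit. If $x$ is one of the chosen points then $x^{T_j}\subseteq\Sigma_j$ for all $j$, and $|x^N|\le\prod_j|x^{T_j}|$. Let $o_j\le v_j$ be the greatest length of a $T_j$-orbit on points. The sets $x^{T_1}$ are disjoint, so summing over the chosen points gives
\begin{equation}\label{eq:prod}
v\le v_1o_2\cdots o_k .
\end{equation}
If $k\ge3$ then $v\le w^{4k/2^{k-1}}\le w^3$, which is false. So $k=2$, and $\Sigma_1$ is the fixed element structure of $S_2$.

Suppose that some involution $\theta\in S_2$ has $\Gamma_\theta\ne\Sigma_1$. Then $\Sigma_1\subset\Gamma_\theta\subset\Gamma$ is a chain of thick suboctagons with proper inclusions. So $w_1\le w^{1/4}$, and (\ref{eq:prod}) gives $v\le w\cdot w^2$, which is again false.

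Hence $\Gamma_\theta=\Sigma_1$ for every involution $\theta\in S_2$. The stabiliser of $\Sigma_1$ in $T_2$ therefore contains $N_{T_2}(S_2)$ and the centraliser of every involution of $S_2$. It is a proper subgroup of $T_2$, since otherwise the simple group $T_2$ would act trivially on $\Sigma_1\supseteq\Gamma_S$, contrary to Lemma~\ref{lem:tower}. Thus $T_2$ has a strongly embedded subgroup. By Bender's Theorem \cite{ben}, $T_2$ is $\PSL_2(q)$, $\Sz(q)$ or $\PSU_3(q)$ with $q$ even. In each case $|T_2:S_2|<|S_2|^2$.

The group $S_2$ acts semiregularly on the elements outside $\Sigma_1$. By (F3), this gives $|S_2|<s$ and $|S_2|<t$. The $T_2$-orbits on points have odd length, and so $o_2\le|T_2:S_2|<w$. Now (\ref{eq:prod}) gives $v<w^2\cdot w$, a final contradiction.
\end{proof}

\section{Groups of Lie type in characteristic two}\label{sect:6}

In this section we prove Theorem~\ref{thm:even}. We refer to \cite[Chapter~2]{GLS} for the structure of $T$ and of its automorphism group.

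Let $U$ be a Sylow $2$-subgroup of $T$, and let $B=N_T(U)$. Let $n_i$ $(i\in I)$ be representatives of the simple reflections, let $X_i\le U$ be the simple root groups, and let $(m_{ij})$ be the Coxeter matrix. For $J\subseteq I$, write $P_J$ for the standard parabolic subgroup $\langle B,n_j\mid j\in J\rangle$. Recall that $O_2(P_J)$ is the only $T$-conjugate of itself contained in $U$. Recall also that $G=TN_G(U)$, and that $N_G(U)$ is soluble.

By Lemma~\ref{lem:basic}, $N_G(U)$ is transitive on the points of $\Gamma_U$. So $\Gamma_U$ is not a thick suboctagon, by Theorem~\ref{thm:simple}. It is therefore a tree, and its points lie on one line.

\begin{lemma}\label{lem:rank1}
We have $|I|\ge2$.
\end{lemma}

\begin{proof}
Suppose that $|I|=1$, and let $z$ be the centre of $\Gamma_U$. Then $z^G=z^T$ and $T_z=B$. So $T$ is $2$-transitive on $z^G$, and any two members of $z^G$ are at the same distance. This is absurd if $z$ is a point. If $z$ is a line then $z^G$ covers all points. It therefore contains a line at distance $2$ or $4$ from $z$, and also a line at distance $6$ or $8$ from $z$.
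\end{proof}

\begin{lemma}\label{lem:parabolic}
The group $T$ is transitive on points, and $\Gamma_U$ has a unique point. Each minimal parabolic subgroup $P_{\{i\}}$ fixes an element $z_i$ of $\Gamma_U$.
\end{lemma}

\begin{proof}
Since $v$ is odd, a subgroup of index $2$ in $G$ is still point-transitive. So we may assume that $N_G(U)$ induces a group of odd order on $I$. Each of its orbits $J$ on $I$ is then a single node, or the set of three end nodes of a diagram of type $D_4$. In particular $J\ne I$, by Lemma~\ref{lem:rank1}.

Put $R=O_2(P_J)$. By Lemma~\ref{lem:basic}, $N_G(R)$ is transitive on the points of $\Gamma_R$. Every nonabelian composition factor of $N_G(R)$ is a group of Lie type of rank $1$ in characteristic~$2$. So $\Gamma_R$ is not a thick suboctagon, by Theorem~\ref{thm:simple} and Lemma~\ref{lem:rank1} applied to $\Gamma_R$. Hence $\Gamma_R$ is a tree. Its centre $z_J$ is fixed by $P_J$ and by $N_G(U)$, and in particular it lies in $\Gamma_U$.

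Suppose that $\Gamma_U$ has more than one point. Then the only element of $\Gamma_U$ fixed by $N_G(U)$ is the line $L$ containing these points. So every $P_J$ fixes $L$, and hence so does $T$. This is impossible, because $T$ is normal in $G$ and Lemma~\ref{lem:basic} and Corollary~\ref{cor:count} show that an involution cannot fix all of $L^G$: these lines are not mutually opposite, so $T$ would fix a point, and thus all points.

So $\Gamma_U$ has a unique point. Since every $T$-orbit on points meets $\Gamma_U$, the group $T$ is point-transitive. Finally, put $z_i=z_J$ for $i\in J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Let $x$ be the point of $\Gamma_U$. It is fixed by $B$, so $T_x=P_J$ for some $J\subset I$. If $i\notin J$, then $z_i$ is a line through $x$, and $n_i$ fixes $z_i$ and moves $x$.

We claim that every line through $x$ is the image under $T_x$ of some $z_i$ with $i\notin J$. Let $y\ne x$ be collinear with $x$. After applying an element of $T_x$, we may assume that $y=x^u$, where $u$ represents an element of the Weyl group that has minimal length in its double coset with respect to $J$. Then $u=u'n_i$ with $u'$ shorter than $u$ and $i\notin J$.

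Suppose that $y$ is not on $z_i$. Then $x^{n_i}$ and $y$ are at distance $4$, with midpoint $x$. Applying $n_i^{-1}$, we see that $x$ and $x^{u'}$ are at distance $4$, with midpoint $x^{n_i}$. The root group $X_i$ fixes $x$. It also fixes $x^{u'}$, because $u'n_i$ is longer than $u'$. So it fixes the midpoint $x^{n_i}$. This is false since $i\notin J$, and the claim is proved.

Suppose that $T_x$ fixes each line $z_i$ with $i\notin J$. Since $t+1\ge3$, at least three of these lines are distinct. If $z_i\ne z_j$, then the relation $(n_in_j)^{m_{ij}}\in B$ yields a closed walk in the incidence graph, of length $4m_{ij}$, without backtracking. Hence $m_{ij}\ge4$. The Coxeter diagram therefore contains a triangle, a contradiction.

So there are $i\notin J$ and $j\in J$ such that $n_j$ moves $z_i$. Now the relation $(n_in_j)^{m_{ij}}\in B$ yields a closed walk of length $2m_{ij}$ without backtracking, and so $m_{ij}\ge8$. Thus $T={}^2F_4(q)$ and $I=\{i,j\}$. The stabilisers of $x$ and $z_i$ are the two maximal parabolic subgroups containing $B$. By the claim, $T$ is transitive on chambers. Hence $\Gamma$ is the coset geometry of these two subgroups, which is the Ree--Tits octagon or its dual.
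\end{proof}

\section{Alternating groups and odd characteristic}\label{sect:7}

In this section we prove Theorem~\ref{thm:odd}. Write $\mu(H)$ for the least degree of a nontrivial permutation representation of a group $H$. Note that $\mu(T)\le v\le w^4$. If $T$ is classical of large dimension $n$ over $\mathbb{F}_q$, then $\mu(T)\ge q^{n/2}$ (see \cite[Table~5.2.A]{KL}). Together with the known orders of the outer automorphism groups, this shows that for all of the groups considered here
\begin{equation}\label{eq:out}
|G:T|=O(\log w).
\end{equation}

\begin{prop}\label{prop:large}
If $T$ is the alternating group $A_n$, or a classical group of dimension $n$ in odd characteristic, then $n$ is bounded.
\end{prop}

\begin{proof}
Let $n$ be large. If $T=A_n$, let $\theta_1,\theta_2,\ldots$ be double transpositions with disjoint supports. If $T$ is classical, split off $4$-dimensional summands from the natural module. If there is a form, take them to be nondegenerate and mutually orthogonal, and of plus type in the orthogonal case. Let $\theta_j\in T$ act as $-1$ on the $j$th summand and as $1$ on the remaining summands.

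Put $D_j=\langle\theta_1,\ldots,\theta_j\rangle$. Let $H_j\le T$ be the natural alternating or quasisimple classical subgroup on the complement of the first $j$ supports or summands. Then $H_j$ centralises $D_j$, and $\theta_{j+1}$ is a noncentral element of $H_j$.

The involution $\theta_1$ fixes at least one point and at most $O(w^2)$ points. By transitivity its conjugates cover all $v$ points, and so $w=O(|\theta_1^G|)$. The class $\theta_1^G$ has size $O(n^4)$ or $q^{O(n)}$, respectively. Hence there is an absolute constant $C$ such that, for each fixed $m$, we have $w\le\mu(H_m)^C$ once $n$ is large. Fix $m$ with $2^m>4C$.

We claim that $H_m$ fixes an element of $\Gamma$. Suppose not. Then for $j\le m$ the structure $\Gamma_{D_j}$ is not a tree, so it is a thick suboctagon, and $H_j$ acts nontrivially on it. Thus $\theta_{j+1}$ acts nontrivially on it. By Lemma~\ref{lem:sub}, $\Gamma_{D_m}$ has at most $w^{4/2^m}<\mu(H_m)$ points. So $H_m$ acts trivially on $\Gamma_{D_m}$, a contradiction.

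Let $z$ be an element fixed by $H_m$. Let $\pi$ be the proportion of the $T$-conjugates of $\theta_1$ that lie in $H_m$. Then $\theta_1$ fixes at least $\pi|z^T|$ elements, and $|z^T|\ge\Phi/|G:T|$. By Corollary~\ref{cor:count} and (\ref{eq:out}), we get $\pi=O(w^{-1}\log w)$.

If $T=A_n$ then $\pi\ge\frac12$ for large $n$. So $w$ is bounded, and hence so is $n$. If $T$ is classical then $\pi\ge q^{-O(1)}$, since $H_m$ has bounded codimension. But $w\ge q^{n/8}$, and so again $n$ is bounded.
\end{proof}

It remains to treat groups $T$ of one fixed Lie type, over $\mathbb{F}_q$, where $q$ is a large power of an odd prime $p$. From here on, implied constants may depend on the type. Let $\bG$ be the corresponding simple algebraic group of adjoint type, with Steinberg endomorphism $F$, so that $T=(\bG^F)'$.

\begin{lemma}\label{lem:torus}
There is an $F$-stable maximal torus $\bA$ of $\bG$ with the following properties. Here $A=\bA\cap T$, and $D=\{a\in A\mid a^4=1\}$.
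\begin{enumerate}
\item $C_\bG(D)^\circ=\bA$.
\item $N_T(\bA)$ is contained in no proper parabolic subgroup of $T$.
\item $|T|=O(|A|\,|T|_p^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\bA$ as follows.
\begin{itemize}
\item In type $C_n$ with $n\ge1$ (which includes $A_1$ and $B_2$), let $q\equiv\epsilon\pmod4$ with $\epsilon=\pm1$. Take a torus on which $F$ acts as the $\epsilon q$th power map.
\item In types ${}^2A_n$ $(n\ge2)$ and ${}^2E_6$, take a torus on which $F$ acts as the $(-q)$th power map.
\item In type ${}^2G_2$, take a torus with $|A|=q+1$.
\item In all other cases, take a maximally split torus.
\end{itemize}
Part 3 is immediate from the order formulae.

For part 1 we must show that no root is trivial on $D$. No root is divisible by $4$ in the weight lattice, and only in type $C_n$ is a root divisible by $2$. In type $C_n$, the group $D$ contains the image of all of the $4$-torsion of the corresponding torus in the simply connected group. In the other types, apart from ${}^2D_n$ and ${}^3D_4$, it contains the image of all of the $2$-torsion. In types ${}^2D_n$ $(n\ge4)$ and ${}^3D_4$, it contains the image of the $2$-torsion of a split maximal torus of the standard subgroup of type $B_{n-1}$ or $G_2$. Every root restricts to a root of that subgroup, so the same argument applies.

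For part 2, suppose that $N_T(\bA)$ lies in a proper $F$-stable parabolic subgroup $\mathbf{P}$. Since $p$ is odd, $D$ lies in a Levi subgroup of $\mathbf{P}$. The connected centre of this Levi subgroup lies in $\bA$ by part 1, and so $\bA\le\mathbf{P}$. If $\bA$ is not maximally split then it was chosen anisotropic, and this is impossible. If $\bA$ is maximally split then $N_T(\bA)$ covers the Weyl group of the $BN$-pair of $T$, and so it lies in no proper parabolic subgroup of $T$.
\end{proof}

\begin{lemma}\label{lem:fixed}
If $q$ is large then $N_T(\bA)$ fixes an element of $\Gamma$.
\end{lemma}

\begin{proof}
The group $N_T(\bA)$ normalises $D$, so it is enough to show that $\Gamma_D$ is a tree. Suppose instead that $\Gamma_D$ is a thick suboctagon, with parameters $(s',t')$. The order of $D$ is bounded. Applying Corollary~\ref{cor:count} along a composition series of $D$, we obtain $\min(s',t')\ge w^\gamma$ for some constant $\gamma>0$, once $q$ is large.

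We now bound the number of orbits of $C_T(D)$ on the points of $\Gamma_D$. The orbits contained in a given $T$-orbit $x^T$ correspond to certain $T_x$-conjugacy classes of homomorphisms $D\to T_x$. Each such class has a representative with image in a given Sylow $2$-subgroup $S$ of $T_x$.

By Jordan's Theorem, $S$ has an abelian normal subgroup $S_0$ of bounded index and bounded rank. There are boundedly many homomorphisms $D\to S/S_0$. The lifts of each of them to $S$ form at most $|H^1(D,S_0)|$ classes under conjugation by $S_0$. This cohomology group has bounded rank and exponent dividing $|D|$, so it has bounded order.

Thus $C_T(D)$ has $O(|G:T|)=O(\log w)$ orbits on the points of $\Gamma_D$. By Lemma~\ref{lem:torus}, the abelian group $A$ has bounded index in $C_T(D)$, and so it also has $O(\log w)$ orbits. But by Lemma~\ref{lem:abelian} it has at least $w^\gamma/2$ orbits. This is a contradiction for large $q$.
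\end{proof}

\begin{lemma}\label{lem:LP}
If $N_T(\bA)\le H\le T$, then $|T:H|=O(|T:H|_p^2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:torus} and the Borel--Tits Theorem \cite[Theorem~3.1.3]{GLS}, we have $O_p(H)=1$. We now apply the theorem of Larsen and Pink \cite[Theorem~0.2]{LP} on finite linear groups of bounded degree in characteristic $p$. It gives normal subgroups $H_2\le H_1$ of $H$ such that $|H:H_1|$ is bounded, $H_2$ is an abelian $p'$-group, and $H_1/H_2$ is a direct product of simple groups $L_j$ of Lie type in characteristic $p$. The number of factors and their ranks are bounded.

An abelian $p'$-subgroup of $L_j$ normalises a maximal torus \cite[II.5.16]{SS}, and so it has order $O(|L_j|/|L_j|_p^2)$. Applying this to the projections of $A\cap H_1$ gives
$$
|A|=O\Big(|H_2|\prod_j|L_j|/|L_j|_p^2\Big)=O\big(|H|/|H|_p^2\big).
$$
The result follows from part 3 of Lemma~\ref{lem:torus}.
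\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By Proposition~\ref{prop:large} it remains only to bound $q$ for each fixed Lie type. Let $q$ be large, and let $z$ be an element fixed by $N_T(\bA)$. By Lemma~\ref{lem:basic} we have $|z^G|=\Phi\tau$ with $\tau\le w^{2/3}+1$.

The index $|T:T_z|$ divides $\Phi\tau$, and the quotient is at most $|G:T|$. Since the three factors $\Phi_\eta$ of $\Phi$ are pairwise coprime, we have $|T:T_z|_p\le\Phi_{-1}\tau=O(w\tau)$. So Lemma~\ref{lem:LP} and (\ref{eq:out}) give
$$
w^3\tau\le\Phi\tau=O(w^2\tau^2\log w).
$$
Hence $w=O(w^{2/3}\log w)$. Thus $w$ is bounded, and therefore so is $q$.
\end{proof}

\appendix

\section{Eigenvalue techniques}\label{app:A}

This appendix contains the linear algebra used above. It is independent of the preceding sections, apart from the definitions in Section~\ref{sect:2}.

Let $A_k$ be the matrix, indexed by the points of $\Gamma$, whose $(x,y)$-entry is $1$ if $d(x,y)=2k$ and is $0$ otherwise. Put $M=A_1+(t+1)I$. This is the product of the incidence matrix with its transpose, so it is positive semidefinite. It satisfies
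$$
M^2=A_2+(s+2t+1)A_1+(t+1)(s+t+1)I .
$$
The following facts are the duals of those in \cite[Appendix~A]{PTV}. The eigenvalues of $M$ are $\Lambda$ (which is simple), the three numbers $\lambda_\eta$, and $0$. If $\theta$ is a collineation mapping $d_k$ points to distance $2k$, then its trace $\chi(\theta)$ on $\ker M$ satisfies
\begin{equation}\label{eq:chi}
(s+t)(s^2+t^2)\,\chi(\theta)=\Phi+(s-1)(s^2+1)d_0-(s^2-s+1)d_1+(s-1)d_2-d_3 .
\end{equation}
The orthogonal projection onto the $\lambda_0$-eigenspace is a positive multiple of
\begin{equation}\label{eq:proj}
I+cA_1-\frac1wA_2-\frac cwA_3+\frac1{w^2}A_4,\qquad\text{where }c=\frac{s-1}{s(t+1)} .
\end{equation}

\begin{lemma}\label{lem:brauer}
Let $p$ be a prime, let $a$ be an integer, and let $V$ be the sum of the eigenspaces of $M$ whose eigenvalues are congruent to $a$ modulo $p$.
\begin{enumerate}
\item Let $\theta$ be a collineation of order $p$, and let $M_\theta$ be the principal submatrix of $M$ indexed by the fixed points. The trace of $\theta$ on $V$ is the multiplicity of $a$ as a root of the characteristic polynomial of $M_\theta$ modulo $p$.
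\item Let $N$ be a $p$-group of collineations all of whose orbits on points have length $n$. Then the space of $N$-invariant vectors in $V$ has dimension $(\dim V)/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection $E$ onto $V$ is a polynomial in $M$ with coefficients in the ring $\mathbb{Z}_p$ of $p$-adic integers. So its image is a direct summand of the permutation module over $\mathbb{Z}_p$. For a $p$-group, transitive permutation modules over $\mathbb{Z}_p$ are indecomposable. By the Krull--Schmidt Theorem, the image of $E$ is therefore isomorphic to the permutation module on a union of orbits. This proves part 2.

For part 1, it follows that the trace of $\theta$ on $V$ is the number of trivial summands of the image of $E$. Consider the map that restricts a matrix commuting with $\theta$ to the fixed points and then reduces it modulo $p$. This map is a ring homomorphism, because all other orbits of $\theta$ have length $p$. It sends $E$ to an idempotent whose rank is the number of trivial summands. The matrix $M_\theta-aI$ is nilpotent modulo $p$ on the image of this idempotent, and invertible on its kernel. The result follows.
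\end{proof}

\begin{lemma}\label{lem:sub}
If $\Gamma$ has a proper thick suboctagon with parameters $(s',t')$, then $(s't')^2\le st$.
\end{lemma}

\begin{proof}
Put $w'=s't'$ and $k=s'(t'+1)$. In the suboctagon, the numbers of points at distance $0,2,4,6,8$ from a given point are $1$, $k$, $kw'$, $kw'^2$ and $s'w'^3$. The principal submatrix of (\ref{eq:proj}) indexed by the points of the suboctagon is positive semidefinite. Its constant row sum is
$$
\Big(1-\frac{w'^2}{w}\Big)\Big(1+ck-\frac{s'w'}{w}\Big),
$$
and so this number is nonnegative. By (F3) we have $s-1\ge s'$, and also $(t'+1)/(t+1)\ge t'/t$. Hence $ck\ge s'w'/w$, so the second factor is positive.
\end{proof}

\begin{lemma}\label{lem:abelian}
An abelian group of collineations of $\Gamma$ has at least $\frac12\min(s,t)$ orbits on points.
\end{lemma}

\begin{proof}
Let $O$ be the orbit of a point $x$. Suppose that $x^g$ and $x^h$ are distinct from $x$ and lie on different lines through $x$. Then $x^{gh}$ is collinear with both of them, and so $x^{gh}=x$. Thus $x^h=x^{g^{-1}}$ is determined by $g$. It follows that the other points of $O$ collinear with $x$ either lie on one line through $x$, or number exactly two. In either case there are at most $s$ of them.

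Let $\mathbf{1}_O$ be the characteristic vector of $O$. Since $M$ is positive semidefinite,
$$
\Lambda|O|^2/v\le\mathbf{1}_O^\top M\mathbf{1}_O\le(s+t+1)|O| .
$$
Hence $|O|\le v(s+t+1)/\Lambda\le2v/\min(s,t)$.
\end{proof}

\end{document}
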